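\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\ve{\varepsilon}
\def\wh{\widehat}
\def\rd{\mathrm{d}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\BB{{\mathbb B}}
\def\cR{{\mathcal R}}
\def\cD{{\mathcal D}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\hh{{\mathsf h}}
\def\ind{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title{Cut points of the Brownian snake and of super-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the range of the Brownian snake, or of super-Brownian motion, in dimension $d\geq 2$ has cut points if and only if $d\geq 7$. In dimension seven, the Hausdorff dimension of the set of cut points is given by a non-intersection exponent and lies strictly between $0$ and $1$.
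\end{abstract}

\section{Introduction}

A point of a connected set is a cut point if its removal disconnects the set. Burdzy \cite{Bur} discovered that Brownian paths in dimensions two and three have cut points, although they intersect themselves during every time interval. We consider the same question for the range of the Brownian snake in $\R^d$. This set is also the range of a cluster of super-Brownian motion and, after normalization, the support of Aldous' integrated super-Brownian excursion \cite{Ald}. For $d=1$ it is an interval, and for $d\geq 8$ it is a topological tree, because the snake has no double points \cite{DIP}. In the six remaining dimensions, the range has self-intersections everywhere and at every scale. We show that cut points survive in exactly one of these dimensions.

To state the results, let $\N_0$ be the excursion measure of the Brownian snake and let $\cR$ be its range. Seen from a typical point, $\cR$ is a Brownian path carrying a Poisson collection of subtrees, with intensity $2\,\rd t\,\N_0$ on each of its two sides. Consider two independent paths of this kind, of duration one, started at a distance of order $\sqrt\ve$ from each other. Let $q_4(\ve)$ be the probability that they do not meet, and let $q_2(\ve)$ be the same probability when one of the paths keeps the subtrees of only one side. Set
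\begin{equation}
\label{defxi}
\xi_d:=\liminf_{\ve\to0}\frac{\log q_4(\ve)}{\log \ve}.
\end{equation}
Our first result (Theorem \ref{exponents}) says that, for $d=6$ and $d=7$,
$$q_2(\ve)=\ve^{(8-d)/2+o(1)}\qquad\hbox{and}\qquad \frac{8-d}{2}<\xi_d<8-d.$$
A Brownian path of duration one has $1/\ve$ pieces of duration $\ve$, so the existence of cut points is decided by comparing $\xi_d$ with $1$. The lower bound equals $1$ when $d=6$ and the upper bound equals $1$ when $d=7$, so the strictness of both inequalities is essential. The main result (Theorem \ref{cutpoints}) is that, $\N_0$ a.e., $\cR$ has no cut point when $2\leq d\leq 6$, whereas cut points are dense in $\cR$ when $d\geq 7$. For $d=7$ they form a set of Hausdorff dimension $2-2\xi_7\in(0,1)$. The same dichotomy holds for super-Brownian motion (Corollary \ref{super}). We do not determine the value of $\xi_7$.

Our starting point is Le Gall's paper \cite{LGB} on the one-dimensional snake. There, the first path to reach a level is a Bessel process of dimension $-3$, and the path reaching the minimum is a Bessel process of dimension $-5$. The two dimensions differ because the subtrees must avoid a half-line on one side of the path in the first case, and on both sides in the second. We replace the half-line by an independent range. The one-sided problem can still be solved at the level of exponents, by counting first intersections and by a Feynman--Kac inequality (Lemma \ref{FK}). The two-sided problem is not explicit. We compare it with the one-sided problem by means of a lower bound on hitting measures that holds at most scales (Lemma \ref{scales}), and of a small change in the intensity of the subtrees.

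Several of these ideas have Brownian ancestors. The reduction of the cut point problem to an exponent is due to Burdzy and Lawler \cite{BL}, and Lawler \cite{Law96} expressed the dimension of the cut set in terms of this exponent by a second moment argument. The observation that a first-intersection decomposition computes the exponent of one path against two is also Lawler's \cite{LawB}. Strict inequalities between Brownian exponents, based on estimates valid at most scales, appear in \cite{BJPP,Law98}. For branching random walks in the critical dimension eight, the order of magnitude of the one-sided non-intersection probability was found by Baran \cite{Bar}. The multiple points of super-Brownian motion were studied in \cite{DIP,Per90}, and the boundary of its range in \cite{HMP,MP}. We know of no earlier result on the cut points of the range in any of the dimensions $2,\ldots,7$.

Section 2 recalls the facts that we use about the Brownian snake and establishes three estimates. Theorems \ref{exponents} and \ref{cutpoints} are stated and proved in Section 3, and Section 4 deals with super-Brownian motion.

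\section{Preliminaries}

We write $\BB(x,r)$ for closed balls in $\R^d$, $p_t$ for the Brownian transition density, and $\dim$ for Hausdorff dimension. The letters $c$ and $C$ stand for positive constants, which may depend on the parameters fixed in each argument, but never on $\ve$ or $n$.

\subsection{The Brownian snake}

Our reference is \cite{LGZ}. Under the excursion measure $\N_x$, the snake $(W_s)_{0\leq s\leq\sigma}$ has lifetime process $\zeta_s$, tip $\wh W_s=W_s(\zeta_s)$ and height $\hh=\sup_s\zeta_s$, and $\N_x(\hh>t)=1/(2t)$. The range $\cR=\wh W([0,\sigma])$ is compact and connected. The occupation measure $\cO$ is the image of Lebesgue measure on $[0,\sigma]$ under $\wh W$. Multiplying space by $\lambda$, lifetimes by $\lambda^2$ and durations by $\lambda^4$ transforms $\N_0$ into $\lambda^2\N_0$. For a compact set $K$, we put
$$u_K(x):=\N_x(\cR\cap K\neq\varnothing).$$
We will use the following known facts.

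\smallskip
\noindent(F1) $\N_x$ a.e., $\wh W$ is H\"older continuous with every exponent smaller than $1/4$. If $d\geq5$, then $\dim\cR=4$ \cite{DIP,LGH}.

\smallskip
\noindent(F2) The function $u_K$ solves $\Delta u=4u^2$ on $K^c$ \cite[Chapter VI]{LGZ}. In dimension one, $\N_0(\min\cR\leq-a)=3/(2a^2)$ (see \cite[Section VI.1]{LGZ}). Applying this to each coordinate gives $u_K(x)\leq C\dist(x,K)^{-2}$. Since $u_K$ is subharmonic, the maximum principle then shows that, if $d\geq 3$,
\begin{equation}
\label{hitball}
u_{\BB(0,\rho)}(x)\leq C\rho^{d-4}|x|^{2-d}\qquad\hbox{for }|x|\geq2\rho.
\end{equation}

\noindent(F3) If $d\geq5$ and $K$ carries a probability measure of finite $(d-4)$-dimensional energy, then $u_K$ does not vanish identically on $K^c$ (\cite{Per90}, \cite[Chapter VI]{LGZ}). By (F1), if $d\in\{6,7\}$, then $\N_0$ a.e. the function $u_\cR$ is positive on a nonempty open set.

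\smallskip
\noindent(F4) Let $d\geq2$ and $x\neq0$. Then $\N_x(0\in\cR)$ is positive if $d\leq 3$ and vanishes if $d\geq4$ \cite{DIP}. In every case, $\N_x(0\in\partial\cR)=0$. For $d\leq3$ this follows, by Fubini's theorem, scaling and rotation invariance, from the fact that $\dim\partial\cR<d$ \cite{HMP,MP}.

\smallskip
Let $B$ be a Brownian motion started from $0$. For a compact set $K$ and $g\geq0$, define
$$S^K_tg(y):=E\Big[g(y+B_t)\,\exp\Big(-2\int_0^tu_K(y+B_s)\,\rd s\Big)\,;\,(y+B([0,t]))\cap K=\varnothing\Big].$$
By time reversal, $S^K_t$ is symmetric with respect to Lebesgue measure.

\begin{lemma}
\label{FK}
For every $\alpha\in(0,1)$ and every Borel set $H$,
$$\int_{K^c}\rd y\;u_K(y)^{1+\alpha}\int_0^\infty \rd t\;S^K_t\ind_H(y)\leq\frac{1}{2(1-\alpha)}\int_{H\setminus K}u_K(x)^\alpha\,\rd x.$$
\end{lemma}

\begin{proof}
On each component of $K^c$, the function $u=u_K$ is either positive or identically zero. Where it is positive,
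$$\tfrac12\Delta u^\alpha-2u\cdot u^\alpha=-2(1-\alpha)u^{1+\alpha}-\tfrac12\alpha(1-\alpha)u^{\alpha-2}|\nabla u|^2\leq-2(1-\alpha)u^{1+\alpha}.$$
Apply It\^o's formula up to the exit times of an increasing sequence of compact subsets of the component. This gives $2(1-\alpha)\int_0^\infty S^K_t(u^{1+\alpha})\,\rd t\leq u^\alpha$ on $K^c$. Integrate over $H\setminus K$ and use the symmetry of $S^K_t$.
\end{proof}

\subsection{Decorated paths}

Let $\theta>0$, and let $\sum_i\delta_{(t_i,\omega_i)}$ be a Poisson point measure with intensity $\theta\,\rd t\,\N_0(\rd\omega)$, independent of $B$. For an interval $I$, set
$$\cD I:=B(I)\cup\bigcup_{t_i\in I}\big(B_{t_i}+\cR(\omega_i)\big).$$
We call $\cD$ a \emph{$\theta$-decorated path}, $B$ its spine, and the sets $B_{t_i}+\cR(\omega_i)$ its subtrees. The set $\cD[s,t]$ is compact and connected. We write $\cO_h$ for the sum of the occupation measures of the subtrees attached during $[0,h]$. A decorated path has stationary independent increments, and its law is invariant under Brownian scaling and under time reversal.

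The next lemma is the classical spine decomposition. It follows from Proposition IV.2 and Lemma V.5 of \cite{LGZ}, together with the invariance of $\N_0$ under time reversal.

\begin{lemma}
\label{palm}
Under the measure $\N_0(\rd\omega)\ind_{[0,\sigma]}(s)\,\rd s$, the ``law'' of $\zeta_s$ is Lebesgue measure on $(0,\infty)$. Given $\zeta_s=h$, the path $W_s$ is a Brownian motion of duration $h$. Given $W_s$, the subtrees branching off $W_s$ before and after time $s$ form two independent Poisson measures with intensity $2\,\ind_{[0,h]}(t)\,\rd t\,\N_{W_s(t)}$.
\end{lemma}

Thus $(\cR,\cO,\wh W_s)$ is distributed as $(\cD[0,h],\cO_h,B_h)$ for a $4$-decorated path, and $\wh W([0,s])$ as $\cD[0,h]$ for a $2$-decorated path. By time reversal, these sets have the same description when they are seen from $\wh W_s$, the root then being at $B_h$.

Let $\cD$ be a $4$-decorated path, $\cD'$ a $\theta$-decorated path with spine $B'$, and $Y$ a random variable with density $p_\ve$, all three independent. We define
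$$q_\theta(\ve):=P\big(\cD[0,1]\cap(Y+\cD'[0,1])=\varnothing\big).$$
Conditioning on $(\cD,Y,B')$ gives
\begin{equation}
\label{Ztheta}
q_\theta(\ve)=E[Z^\theta],\qquad Z:=\ind\{Y+B'\hbox{ avoids }\cD[0,1]\hbox{ during }[0,1]\}\;e^{-\int_0^1u_{\cD[0,1]}(Y+B'_t)\,\rd t}.
\end{equation}

\begin{lemma}
\label{occupation}
Let $d\in\{6,7\}$ and $\gamma,M>0$, and consider a $4$-decorated path. For all small $\ve$ and all $y\in\R^d$,
$$P\big(\cO_1*p_\ve(y)>\ve^{(4-d)/2-\gamma}\big)\leq\ve^M.$$
\end{lemma}

\begin{proof}
By scaling, it is enough to find $c>0$ such that $\sup_yE[\exp(c\,\cO_\infty*p_1(y))]\leq 2$. Let $G$ be the Green operator of Brownian motion and let $g(x)=(1+|x-y|)^{2-d}$. Since $d>4$, we have $G(p_1(\cdot-y))\leq Cg$, $G(g^2)\leq Cg$ and $Gg\leq C$. The functions $g_k(x)=\N_x((\cO*p_1(y))^k)/k!$ satisfy the usual moment recursion (see \cite{LGH})
$$g_1=G(p_1(\cdot-y)),\qquad g_k=2\sum_{j=1}^{k-1}G(g_jg_{k-j}).$$
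Comparison with the Catalan recursion gives $g_k\leq C_1^kg$ for some constant $C_1$. If $c\leq1/(2C_1)$, the exponential formula for Poisson measures therefore yields
$$E[\exp(c\,\cO_\infty*p_1(y))]\leq E\Big[\exp\Big(8C_1c\int_0^\infty g(B_t)\,\rd t\Big)\Big].$$
Since $Gg\leq C$, Khas'minskii's lemma bounds the right-hand side by $2$ when $c$ is small.
\end{proof}

The last lemma says that a decorated path is easy to hit at most scales.

\begin{lemma}
\label{scales}
Let $d\in\{6,7\}$ and $\theta>0$. Let $\cD$ be a $\theta$-decorated path, $B'$ a Brownian motion and $Y$ a variable with density $p_\ve$, all independent. Set
$$\Psi:=\int_\ve^1\N_{Y+B'_t}\big(\hh>t,\ \cR\cap\cD[0,1]\neq\varnothing\big)\,\rd t.$$
For every $M,\gamma>0$ there is $c>0$ such that, for all small $\ve$,
$$P\big(\Psi\leq c\log(1/\ve)\big)\leq\ve^M\qquad\hbox{and}\qquad P\big(u_{\cD[0,1/4]}(Y)\leq\ve^{-1+\gamma}\big)\leq\ve^M.$$
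\end{lemma}

\begin{proof}
For a compact set $K$, put $v_K(x)=\N_x(\hh>1,\cR\cap K\neq\varnothing)$. By the branching property at height one, $v_K$ is at least the value at time $1$ of the solution $V$ of $\partial_tV=\frac12\Delta V-2V^2$ with initial value $u_K\wedge1$. Since $V\leq1$, we get $v_K\geq e^{-2}p_1*(u_K\wedge1)$. Hence $v_K$ is bounded away from zero on every ball as soon as $u_K$ is positive on some open set.

We may assume that $\gamma<1/2$. Let $n=\lfloor\log_4(1/\ve)\rfloor$, and for $1\leq k\leq n$ set
$$A_k:=2^k\Big(|Y|+\sup_{t\leq4^{-k}}|B_t|+\sup_{t\leq 4^{-k}}|B'_t|\Big).$$
For $k<n$, let $G_k$ be $2^k$ times the sum of the oscillations of $B$ and $B'$ on $[4^{-k-1},4^{-k}]$, and let $G_n=A_n$. The variables $G_k$ are independent and have uniformly Gaussian tails. Moreover $A_k\leq\sum_{j\geq k}2^{k-j}G_j$, so that $\sum_kA_k\leq2\sum_kG_k$. By the exponential Markov inequality, we can choose $A$ such that, with probability at least $1-4^{-(M+1)n}$, at most $\gamma n/4$ indices satisfy $A_k>A$.

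The sets $K_k:=2^k(\cD[4^{-k-1},4^{-k}]-B_{4^{-k-1}})$ are independent and identically distributed. By (F3) and the first paragraph, $m_k:=\inf_{|x|\leq A}v_{K_k}(x)$ is a.s. positive. If $\delta>0$ is small enough, then with probability at least $1-4^{-(M+1)n}$, at most $\gamma n/4$ indices $k<n$ satisfy $m_k<\delta$.

Call $k\in\{1,\ldots,n-1\}$ good if $A_k\leq A$ and $m_k\geq\delta$. For such a $k$, scaling gives
$$\N_{Y+B'_t}\big(\hh>4^{-k},\ \cR\cap\cD[0,1/4]\neq\varnothing\big)\geq\delta\,4^k\qquad\hbox{for every }t\in[0,4^{-k}].$$
Outside an event of probability $2\cdot4^{-(M+1)n}$, all but $\gamma n/2$ indices are good. Each good index contributes at least $3\delta/4$ to $\Psi$, which proves the first bound. Taking $t=0$ and a good index $k\geq n-2-\gamma n/2$ proves the second one.
\end{proof}

\section{The main results}

We begin with the exponents. Recall the definition \eqref{defxi} of $\xi_d$.

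\begin{theorem}
\label{exponents}
Let $d\in\{6,7\}$. Then $q_2(\ve)=\ve^{(8-d)/2+o(1)}$ as $\ve\to0$, and
$$\frac{8-d}{2}<\xi_d<8-d.$$
In particular, $\xi_6>1$ and $\frac12<\xi_7<1$.
\end{theorem}

\begin{proof}
\emph{Step 1: lower bound on $q_2$.} Consider two snakes $W,W'$ under the measure $\mathbf{M}=\int\rd x\,\N_x\otimes\N_0$. By (F3), their ranges intersect on a set of positive measure. On this set, let $T$ be the first time at which $\wh W$ visits $\cR'$, and let $T'$ be the first time at which $\wh W'$ visits $\wh W_T$. Ranges have zero Lebesgue measure, so $\mathbf{M}$ a.e. neither root belongs to the other range, and thus $\zeta_T>0$ and $\zeta'_{T'}>0$.

Fix $\gamma\in(0,1/4)$. By scaling and (F1), there are constants $A,r_0$ and a set $E$ of positive $\mathbf{M}$-measure on which the following holds. For every $r<r_0$, $s\in[T-r,T)$ and $s'\in[T',T'+r]$,
\begin{equation}
\label{firsthit}
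\zeta_s,\zeta'_{s'}\in[1,A],\qquad|\wh W_s-\wh W'_{s'}|\leq\rho:=r^{1/4-\gamma},\qquad\wh W([0,s])\cap\cR'=\varnothing.
\end{equation}
So the $\mathbf{M}$-integral of the Lebesgue measure of the set of pairs $(s,s')$ satisfying \eqref{firsthit} is at least $cr^2$. We compute this integral by applying Lemma \ref{palm} to both snakes, seen from $\wh W_s$ and $\wh W'_{s'}$. Because of the integration over $x$, the difference $y=\wh W_s-\wh W'_{s'}$ is distributed according to Lebesgue measure, independently of the two decorated paths. Shortening both paths to duration one, and taking $\cD'$ to be $2$-decorated, we obtain
$$c\,r^2\leq A^2\int_{|y|\leq\rho}P\big(\cD[0,1]\cap(y+\cD'[0,1])=\varnothing\big)\,\rd y\leq C\rho^d\,q_2(\rho^2).$$
As $\gamma$ is arbitrary, $q_2(\ve)\geq\ve^{(8-d)/2+o(1)}$.

\smallskip
\emph{Step 2: upper bound on $q_2$.} Fix $\alpha\in(0,1)$ and $\gamma>0$, and put $R=\ve^{-\gamma}$. By Lemmas \ref{occupation} and \ref{scales} and a Gaussian bound, outside an event of probability $O(\ve^4)$ we have, for every $h\in[1/2,1]$,
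$$u_{\cD[0,h]}(Y)\geq\ve^{-1+\gamma},\qquad\cO_h*p_\ve(Y)\leq\ve^{(4-d)/2-\gamma},\qquad\sup_{t\leq1}|Y+B'_t-B_h|\leq R.$$
Write $E_h$ for the event that the first two inequalities hold. If $Y+\cD'[0,1]$ avoids $\cD[0,1]$, then $Y+\cD'[0,t]$ avoids $\cD[0,h]$ for every $t\leq1$. Therefore
$$q_2(\ve)\leq C\ve^4+E\Big[\ind_{E_h}\int_0^1S_t^{\cD[0,h]}\ind_{\BB(B_h,R)}(Y)\,\rd t\Big].$$
We integrate over $h\in[1/2,1]$ and use Lemma \ref{palm}, viewing $\cD[0,h]$ as the range seen from $\wh W_s$. With
$$w:=\int_0^1S^\cR_t\ind_{\BB(0,R)}\,\rd t,\qquad F:=\big\{y\notin\cR:\ u_\cR(y)\geq\ve^{-1+\gamma},\ \cO*p_\ve(y)\leq\ve^{(4-d)/2-\gamma}\big\},$$
this gives
\begin{align*}
\tfrac12q_2(\ve)&\leq C\ve^4+\N_0\Big(\ind_{\{\hh\geq1/2\}}\int_F\cO*p_\ve(y)\,w(y)\,\rd y\Big)\\
&\leq C\ve^4+\ve^{(4-d)/2-\gamma}\,\ve^{(1-\gamma)(1+\alpha)}\;\N_0\Big(\ind_{\{\hh\geq1/2\}}\int_{\cR^c}u_\cR(y)^{1+\alpha}\,w(y)\,\rd y\Big).
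\end{align*}
By Lemma \ref{FK} and (F2), the last $\N_0$-integral is at most
$$C\,\N_0\Big(\ind_{\{\hh\geq1/2\}}\int_{\BB(0,R)}\dist(x,\cR)^{-2\alpha}\,\rd x\Big).$$
By \eqref{hitball}, for $\rho\leq1$, the volume of $\{x\in\BB(0,R):\dist(x,\cR)\leq\rho\}$ has integral at most $C\rho^{d-4}R^2$ under $\N_0(\,\cdot\,;\hh\geq1/2)$, which is a measure of total mass one. Since $d-4>2\alpha$, summing over dyadic values of $\rho$ bounds the last display by $CR^d$. Letting $\gamma\to0$ and $\alpha\to1$, we get $q_2(\ve)\leq\ve^{(8-d)/2+o(1)}$.

\smallskip
\emph{Step 3: lower bound on $\xi_d$.} We have $Z\leq e^{-\Psi}$, with $Z$ as in \eqref{Ztheta} and $\Psi$ as in Lemma \ref{scales}. Hence, for some $c>0$ and all small $\ve$,
$$q_4(\ve)=E[Z^4]\leq\ve^4+\ve^{2c}E[Z^2]=\ve^4+\ve^{2c}q_2(\ve).$$
By Step 2, $\xi_d>(8-d)/2$.

\smallskip
\emph{Step 4: upper bound on $\xi_d$.} Jensen's inequality gives $q_4\geq q_2^2$, and we must gain a power of $\ve$. Let $\cD'$ be $2$-decorated. Call a subtree of $\cD$ \emph{tall} if it is attached at a time $t\in[\ve,1]$ and its height exceeds $t$. The number $N$ of tall subtrees is Poisson with mean $\nu=2\log(1/\ve)$. For $\lambda>0$, let $Q(\lambda)$ be the probability that $\cD[0,1]$ avoids $Y+\cD'[0,1]$ when the intensity of tall subtrees is multiplied by $\lambda$. Then $Q(1)=q_2(\ve)$ and
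$$Q(\lambda)=E\big[\ind_{E'}\,e^{-4\lambda\Psi'}\big],\qquad\Psi':=\int_\ve^1\N_{B_t}\big(\hh>t,\ \cR\cap(Y+\cD'[0,1])\neq\varnothing\big)\,\rd t,$$
where $E'$ is the event that the spine of $\cD[0,1]$ and its subtrees that are not tall avoid $Y+\cD'[0,1]$. In particular, $\log Q$ is convex.

Apply Lemma \ref{scales} with the roles of the two paths exchanged. It provides a constant $\Lambda\geq2$ such that $Q(\Lambda)\leq\ve^3$ for all small $\ve$. On the other hand, $Q(1)\geq\ve^2$ for small $\ve$, by Step 1. By convexity, for $s\in(0,1)$,
\begin{equation}
\label{convex}
Q(1-s)\geq Q(1)\Big(\frac{Q(1)}{Q(\Lambda)}\Big)^{s/(\Lambda-1)}\geq q_2(\ve)\,\ve^{-s/(\Lambda-1)}.
\end{equation}
We can also obtain $Q(1-s)$ by a change of measure, namely $Q(1-s)=E[Z^2L]$ with $L=(1-s)^Ne^{s\nu}$. Since $E[L^2]=e^{\nu s^2}=\ve^{-2s^2}$, the Cauchy--Schwarz inequality gives $Q(1-s)^2\leq q_4(\ve)\,\ve^{-2s^2}$. We combine this with \eqref{convex} for $s=1/(2\Lambda-2)$, and get
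$$q_4(\ve)\geq q_2(\ve)^2\,\ve^{-2s^2}.$$
By Step 1, $\xi_d\leq8-d-2s^2$.
\end{proof}

We now come to the cut points.

\begin{theorem}
\label{cutpoints}
The following properties hold $\N_0$ a.e.
\begin{enumerate}
\item[\rm(i)] If $2\leq d\leq6$, the set $\cR\setminus\{z\}$ is connected for every $z\in\R^d$.
\item[\rm(ii)] If $d\geq7$, the cut points of $\cR$ are dense in $\cR$.
\item[\rm(iii)] If $d=7$, the set of all cut points of $\cR$ has Hausdorff dimension $2-2\xi_7\in(0,1)$.
\end{enumerate}
\end{theorem}

By scaling, the same holds under $\N_0(\cdot\mid\sigma=1)$, that is, for the support of integrated super-Brownian excursion. The proof rests on two propositions about a $4$-decorated path $\cD$. In both of them we use the following consequence of \eqref{defxi}: if $d\in\{6,7\}$ and $\eta\in(0,1/2)$, then
\begin{equation}
\label{qbound}
q_4(\ve)\leq C\,\ve^{\xi_d-\eta}\qquad\hbox{for every }\ve>0.
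\end{equation}

Say that $t>0$ is a \emph{cut time} if $\cD[0,t-\delta]\cap\cD[t+\delta,\infty)=\varnothing$ for every $\delta\in(0,t)$. If $t$ is a cut time and is not one of the countably many times at which a subtree is attached, then $\cD[0,t]\cap\cD[t,h]=\{B_t\}$ for every $h>t$. In that case $B_t$ is a cut point of $\cD[0,h]$.

\begin{proposition}
\label{existence}
Let $d\geq7$. Almost surely, for every $h>0$, the set of cut times in $(0,h)$ has dimension at least $1-\xi_7$.
\end{proposition}

\begin{proof}
A cut time for the first seven coordinates is a cut time, so we take $d=7$ and write $\xi=\xi_7$. Fix $\gamma\in(0,1-\xi)$ and $\eta>0$ such that $\gamma+\xi+4\eta<1$, and put $\beta=\xi+\eta$ and $a_n=q_4(2^{-n})$. If $2^{-n-1}\leq\ve\leq2^{-n}$, then $p_\ve\leq Cp_{2^{-n}}$ and so $q_4(\ve)\leq Ca_n$. It follows from \eqref{defxi} that $2^{\beta n}a_n$ is unbounded. Hence there are infinitely many $n\geq 2$ such that
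\begin{equation}
\label{record}
a_{n-k}\leq2^{\beta k}a_n\qquad\hbox{for }0\leq k\leq n,
\end{equation}
and we only consider these values of $n$. Note that $a_n\geq a_02^{-\beta n}$, and that $a_0>0$ by the same density comparison.

Extend $\cD$ to negative times by an independent copy. Let $I\subset[1/4,1/2]$ be a dyadic interval of length $2^{-n}$. For $0\leq k\leq n$, let $I^k$ be the closed $2^{-k}$-neighborhood of $I$, and let $E_{I,k}$ be the event
$$\cD[\min I^k,\min I]\cap\cD[\max I,\max I^k]=\varnothing.$$
It has probability $a_{n-k}$. Let $\Delta_{I,k}$ be the total increment of $B$ over $I^k\setminus I^{k+1}$ if $k<n$, and over $I^n$ if $k=n$. For a constant $L$, set
$$F_{I,k}:=\{|\Delta_{I,k}|\leq L(k+1)2^{-k/2}\},\qquad A_{I,m}:=E_{I,m}\cap\bigcap_{k=m}^nF_{I,k},\qquad A_I:=A_{I,0}.$$
For $k<n$, the event $E_{I,k+1}$ contains $E_{I,0}$ and is independent of $F_{I,k}$. Using \eqref{record}, we get $P(E_{I,0}\setminus F_{I,k})\leq C2^{\beta k}a_nP(F_{I,k}^c)$ for all $k\leq n$. By Gaussian bounds, we can fix $L$, independently of $n$, so that
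\begin{equation}
\label{first}
P(A_I)\geq a_n/2.
\end{equation}

We claim that, for any two such intervals $I,J$, and all distinct $x\in I$, $y\in J$,
\begin{equation}
\label{second}
P(A_I\cap A_J)\leq C\,a_n^2\,|x-y|^{-\xi-4\eta}.
\end{equation}
If $\dist(I,J)<2^{1-n}$, this follows from $P(A_I)\leq a_n\leq Ca_n^22^{\beta n}$. Otherwise, suppose that $I$ lies to the left of $J$, and choose $m\in[3,n]$ such that $2^{1-m}\leq\dist(I,J)<2^{2-m}$. Let $s=\min I^m-2^{-m}$ and $t=\max J^m$. On $A_I\cap A_J$, the events $A_{I,m}$ and $A_{J,m}$ occur, and
\begin{equation}
\label{outer}
\cD[s-1/2,s]\cap\cD[t,t+1/2]=\varnothing.
\end{equation}
The events $A_{I,m}$ and $A_{J,m}$ are independent, and each has probability at most $2^{\beta m}a_n$.

Condition on the increments and the subtrees over $I^m\cup J^m$, and suppose that both events occur. Then $B_t-B_s$ is Gaussian, with a mean $z$ such that $|z|\leq C(m+1)2^{-m/2}$, and with a variance $v\in[2^{-m},3\cdot2^{-m}]$. With $V=6(m+1)^22^{-m}$, its density satisfies
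$$p_v(\cdot-z)\leq(V/v)^{7/2}\exp\Big(\frac{|z|^2}{2(V-v)}\Big)\,p_V\leq C(m+1)^7p_V.$$
The conditional probability of \eqref{outer} is therefore at most $C(m+1)^7q_4(2V)$, which is at most $C2^{-m(\xi-2\eta)}$ by \eqref{qbound}. Multiplying the three bounds gives \eqref{second}.

Let $\mu_n$ be the measure with density $a_n^{-1}\sum_I\ind_{A_I}\ind_I$. By \eqref{first} and \eqref{second},
$$E[\mu_n(\R)]\geq\frac18,\qquad E[\mu_n(\R)^2]\leq E\Big[\iint\frac{\mu_n(\rd x)\mu_n(\rd y)}{|x-y|^\gamma}\Big]\leq C.$$
By the Paley--Zygmund and Markov inequalities, with positive probability there is a subsequence along which the mass of $\mu_n$ is bounded below and its $\gamma$-energy is bounded above. A weak limit point is then a nonzero measure of finite $\gamma$-energy. Every point $t$ of its support is a limit of intervals $I$ for which $A_I$ holds. So, with positive probability, the set
$$\big\{t\in[1/4,1/2]:\ \cD[0,t-\delta]\cap\cD[t+\delta,1]=\varnothing\hbox{ for all }\delta\in(0,t)\big\}$$
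has dimension at least $\gamma$.

By (F1), the set $K=\cD[0,1/2]$ has dimension $4<d-2$, so it is polar for Brownian motion, and $B$ a.s. avoids $K$ during $[1,\infty)$. The function $u_K$ is locally bounded on $K^c$, and it is $O(|x|^{-5})$ at infinity by \eqref{hitball}. Hence $\int_1^\infty u_K(B_t)\,\rd t<\infty$ a.s. Conditionally on the evolution up to time $1$, there is thus a.s. a positive probability that $\cD[1,\infty)$ avoids $K$. It follows that, with positive probability, the set of cut times in $[1/4,1/2]$ has dimension at least $\gamma$.

Finally, the rescaled increments and subtrees of $\cD$ over the intervals $[4^k,4^{k+1}]$, $k\in\Z$, form an i.i.d. sequence that determines $\cD$ on $[0,\infty)$. Scaling time by $4$ acts as the shift on this sequence. By the ergodic theorem, a.s. there are infinitely many $k\geq1$ for which the cut times in $4^{-k}[1/4,1/2]$ form a set of dimension at least $\gamma$. We conclude by letting $\gamma$ increase to $1-\xi$.
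\end{proof}

A cut point need not come from a cut time, because subtrees may pass through it. The next proposition takes this into account. Let $\cS$ be the set of all $z\notin\{B_0,B_1\}$ such that $B_0$ and $B_1$ lie in different connected components of $\cD[0,1]\setminus\{z\}$.

\begin{proposition}
\label{covering}
Almost surely, $\cS$ is empty if $2\leq d\leq6$, and $\dim\cS\leq2-2\xi_7$ if $d=7$.
\end{proposition}

\begin{proof}
Put $\xi=\xi_6$ if $d\leq6$, and $\xi=\xi_7$ if $d=7$. Two sets whose projections are disjoint are themselves disjoint. So the function $q_4$ in a dimension $d\leq 6$ is bounded by the function $q_4$ in dimension six, and \eqref{qbound} holds with the exponent $\xi-\eta$ in all cases.

Fix small numbers $\tau,\eta>0$ and a large number $K$, to be chosen in terms of $\eta$. Let $\cS_\tau$ be the set of points of $\cS$ that are not visited by $B$ during $[0,2\tau]\cup[1-2\tau,1]$. The set $\cS$ is the increasing union of the $\cS_\tau$ as $\tau\downarrow0$. Let $\ve=2^{-n}$ and $r=\ve^{1/2-\eta}$. Consider triples $(s,t,j)$, where $s<t$ are multiples of $\ve$ in $[\tau,1-\tau]$ and $j\in(r/d)\Z^d$. For such a triple, set $b=B_s+j$ and $\Gamma=\BB(b,r)$. We call the triple \emph{admissible} if:
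\begin{enumerate}
\item[(a)] $|B_s-b|\leq(K+3)r$ and $|B_t-b|\leq(K+3)r$;
\item[(b)] the spines of $\cD[s-\tau,s]$ and $\cD[t,t+\tau]$ avoid $\BB(b,Kr)$;
\item[(c)] no subtree of these two decorated paths contains $\Gamma$;
\item[(d)] the two decorated paths become disjoint once the subtrees that meet $\Gamma$ are deleted.
\end{enumerate}

Almost surely, every $z\in\cS_\tau$ belongs, for all large $n$, to the ball $\Gamma$ of an admissible triple. Indeed, $B$ must visit $z$. Let $s$ be the last multiple of $\ve$ strictly before the first visit of $B$ to $\BB(z,(K+1)r)$, and let $t$ be the first multiple of $\ve$ strictly after the last visit in $[0,1]$. For large $n$, both belong to $[\tau,1-\tau]$. Choose $j$ so that $|b-z|<r$. Then (b) is clear, and (a) follows for large $n$ from the modulus of continuity of $B$. Since $d\geq2$, a cut point cannot be an interior point, which gives (c). Finally, the two sets in (d) avoid $z$ and are joined to $B_0$ and $B_1$ respectively by parts of the spine that avoid $z$. They are therefore disjoint.

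We now estimate the probability that a given triple is admissible. The two decorated paths, seen from $B_s$ and $B_t$, are independent of each other and of $B_t-B_s$. Condition on $B_t-B_s$ and on both spines, and assume (a) and (b). Let $\Pi$ be the conditional probability that the two complete decorated paths are disjoint, and let $\Pi^*$ be that of (c) and (d). Define
$$f_0(x):=\N_x(\cR\cap\Gamma\neq\varnothing,\ \Gamma\not\subset\cR),\qquad f_1(x):=\N_x(\Gamma\subset\cR),$$
and let $J_i$ be the integral of $4f_i$ along the two spines. The event (d) is independent of the subtrees that meet $\Gamma$. If its conditional probability is $\Pi_0$, then $\Pi^*=e^{-J_1}\Pi_0$ and $\Pi\geq e^{-J_0-J_1}\Pi_0$. Hence
\begin{equation}
\label{twobounds}
\Pi^*\leq\min\big(e^{-J_1},\,e^{J_0}\Pi\big).
\end{equation}
By scaling, $f_i(x)=|x-b|^{-2}\phi_i(r/|x-b|)$ for two functions $\phi_0,\phi_1$. By (F4), $\phi_0(\rho)$ decreases to $0$ as $\rho\downarrow0$, while $\phi_1(\rho)$ increases to a positive limit if $d\leq3$.

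If $d\leq3$, we choose $K$ so that $f_0\leq\eta f_1$ outside $\BB(b,Kr)$. Then $J_0\leq\eta J_1$, and a weighted geometric mean of the two bounds in \eqref{twobounds} gives $\Pi^*\leq\Pi^{1/(1+\eta)}\leq\Pi^{1-\eta}$.

If $d\geq4$, the process $|x+B_u|^{-1}\exp(\frac12\int_0^u|x+B_v|^{-2}\rd v)$ is a supermartingale for $x\neq0$. By the Cauchy--Schwarz inequality,
$$E\Big[\exp\Big(\frac14\int_0^1|x+B_v|^{-2}\,\rd v\Big)\Big]\leq Cr^{-1/2}\qquad\hbox{for }r\leq|x|\leq1.$$
So the integral exceeds $20\log(1/\ve)$ with probability $O(\ve^4)$. We choose $K$ so that $160\,\phi_0(1/K)\leq\eta$. Outside an event of probability $O(\ve^4)$, we then have $J_0\leq\eta\log(1/\ve)$ and $\Pi^*\leq\ve^{-\eta}\Pi$.

Let $\pi(y)$ be the probability that two independent $4$-decorated paths of duration $\tau$, started from $0$ and $y$, are disjoint. In both cases, Jensen's inequality shows that the probability that $(s,t,j)$ is admissible is at most
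$$C\ve^4+\ve^{-\eta}\int_{|y|\leq2(K+3)r}p_{t-s}(y)\,\pi(y)^{1-\eta}\,\rd y.$$
On the domain of integration, $p_{t-s}\leq C(r^2/(t-s))^{d/2}p_{r^2}$. By Jensen's inequality again, the integral is at most $C(r^2/(t-s))^{d/2}q_4(r^2/\tau)^{1-\eta}$. Condition (a) leaves a bounded number of choices for $j$. Summing over all triples, and using $d\geq2$ and \eqref{qbound}, we find that the expected number of admissible triples is at most
$$C\ve^2+C\,\ve^{-1-\eta}\,q_4(r^2/\tau)^{1-\eta}\sum_{k\leq1/\ve}\Big(\frac{r^2}{k\ve}\Big)^{d/2}\leq C\,\ve^{\xi-1-20\eta}.$$
If $d\leq6$, then $\xi>1$ by Theorem \ref{exponents}. For small $\eta$, a.s. there is no admissible triple when $n$ is large, and so $\cS_\tau=\varnothing$. If $d=7$, summing over $n$ the powers of the radii of the balls $\Gamma$ gives $\dim\cS_\tau\leq(1-\xi+20\eta)/(1/2-\eta)$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutpoints}]
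Let $2\leq d\leq7$. By Lemma \ref{palm}, Proposition \ref{covering} and scaling, $\N_0$ a.e., for almost every $s\in[0,\sigma]$, the set of points that separate $0$ from $\wh W_s$ in $\cR$ is empty if $d\leq6$, and has dimension at most $2-2\xi_7$ if $d=7$. Choose a countable dense set of such times. If $z\neq0$ is a cut point, $\cR\setminus\{z\}$ is the disjoint union of two nonempty relatively open sets, and the one that does not contain $0$ contains $\wh W_s$ for one of the chosen times. This proves the upper bound in (iii), and shows that $\cR$ has no cut point other than $0$ when $d\leq6$.

By Lemma \ref{palm} and scaling, the latter property means that, for every $h>0$, a.s. $\cD[0,h]$ has no cut point other than $B_0$. By time reversal, it has no cut point other than $B_h$. Since $B_0\neq B_h$, it has no cut point at all, and (i) follows.

Let $d\geq7$, and apply Lemma \ref{palm} to the range seen from $\wh W_s$. By Proposition \ref{existence}, $\N_0$ a.e., for almost every $s$, the point $\wh W_s$ is a limit of cut points. This gives (ii). By Kaufman's theorem \cite{Kau}, a.s. $\dim B(E)=2\dim E$ for all sets $E$ of times simultaneously. So Proposition \ref{existence} also gives the lower bound in (iii).
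\end{proof}

\section{Applications to super-Brownian motion}

Let $X$ be a super-Brownian motion in $\R^d$ with branching mechanism $2u^2$, started from $\delta_0$. Its range $\cR^X$ is the closure of the union of the supports of the measures $X_t$, $t\geq0$. By \cite[Section IV.4]{LGZ}, we may construct $X$ from a Poisson measure $\sum_i\delta_{\omega^i}$ with intensity $\N_0$, in such a way that
$$\cR^X=\bigcup_i\cR^i,\qquad\cR^i:=\cR(\omega^i).$$
There are infinitely many sets $\cR^i$ and they all contain $0$, but only finitely many of them leave any given neighborhood of $0$.

\begin{corollary}
\label{super}
If $2\leq d\leq6$, then a.s. $\cR^X$ has no cut point. If $d\geq7$, then a.s. the cut points of $\cR^X$ are dense in $\cR^X$. If $d=7$, they form a set of Hausdorff dimension $2-2\xi_7$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{palm} to two independent snakes. Up to an equivalent change of measure, the union of their ranges is the union of two independent $4$-decorated paths started from $0$. Reversing one of them, we see that this union is a translate of a single $4$-decorated path, to which parts (i) and (iii) of Theorem \ref{cutpoints} apply. Hence, a.s. for all $i\neq j$, the set $\cR^i\cup\cR^j$ has no cut point if $2\leq d\leq6$, and its cut points form a set of dimension $2-2\xi_7$ if $d=7$. Any two points of $\cR^X$ lie in one of these sets, so every cut point of $\cR^X$ is a cut point of one of them. This gives the first assertion and the upper bound in the last one.

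Suppose that $d\geq7$. For each $i$, the set $F^i=\bigcup_{j\neq i}\cR^j$ is compact, and it has zero Lebesgue measure by (F1). By the Palm formula for Poisson measures and Lemma \ref{palm}, a.s. for every $i$ and almost every $s$, the point $\wh W_s(\omega^i)$ does not belong to $F^i$. Seen from this point, $\cR^i$ is a decorated path $\cD[0,h]$, and $\cD[0,t]$ avoids $F^i$ when $t$ is small. For all but countably many small cut times $t$, we thus have
$$\cD[0,t]\cap\big(\cD[t,h]\cup F^i\big)=\{B_t\},$$
so that $B_t$ is a cut point of $\cR^X$. Proposition \ref{existence} and Kaufman's theorem complete the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ald} D. Aldous, Tree-based models for random distribution of mass. \emph{J. Statist. Phys.} 73 (1993), 625--641.

\bibitem{Bar} Z. Baran, Intersections of branching random walks on $\Z^8$. Preprint.

\bibitem{BJPP} C. J. Bishop, P. W. Jones, R. Pemantle, Y. Peres, The dimension of the Brownian frontier is greater than 1. \emph{J. Funct. Anal.} 143 (1997), 309--336.

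\bibitem{Bur} K. Burdzy, Cut points on Brownian paths. \emph{Ann. Probab.} 17 (1989), 1012--1036.

\bibitem{BL} K. Burdzy, G. F. Lawler, Nonintersection exponents for Brownian paths. II. Estimates and applications to a random fractal. \emph{Ann. Probab.} 18 (1990), 981--1009.

\bibitem{DIP} D. A. Dawson, I. Iscoe, E. A. Perkins, Super-Brownian motion: path properties and hitting probabilities. \emph{Probab. Theory Related Fields} 83 (1989), 135--205.

\bibitem{HMP} J. Hong, L. Mytnik, E. Perkins, On the topological boundary of the range of super-Brownian motion. \emph{Ann. Probab.} 48 (2020), 1168--1201.

\bibitem{Kau} R. Kaufman, Une propri\'et\'e m\'etrique du mouvement brownien. \emph{C. R. Acad. Sci. Paris S\'er. A} 268 (1969), 727--728.

\bibitem{LawB} G. F. Lawler, \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem{Law96} G. F. Lawler, Hausdorff dimension of cut points for Brownian motion. \emph{Electron. J. Probab.} 1 (1996), paper 2.

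\bibitem{Law98} G. F. Lawler, Strict concavity of the intersection exponent for Brownian motion in two and three dimensions. \emph{Math. Phys. Electron. J.} 4 (1998), paper 5.

\bibitem{LGZ} J.-F. Le Gall, \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.

\bibitem{LGH} J.-F. Le Gall, The Hausdorff measure of the range of super-Brownian motion. In: \emph{Perplexing Problems in Probability}, 285--314. Birkh\"auser, 1999.

\bibitem{LGB} J.-F. Le Gall, Bessel processes, the Brownian snake and super-Brownian motion. In: \emph{S\'eminaire de Probabilit\'es XLVII}, Lecture Notes in Math. 2137, 89--105. Springer, 2015.

\bibitem{MP} L. Mytnik, E. Perkins, The dimension of the boundary of super-Brownian motion. \emph{Probab. Theory Related Fields} 174 (2019), 821--885.

\bibitem{Per90} E. Perkins, Polar sets and multiple points for super-Brownian motion. \emph{Ann. Probab.} 18 (1990), 453--491.

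\end{thebibliography}

\end{document}
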